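\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\title{The classification of four-dimensional semifields over $\mathbb{F}_q$ for $q>32$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}

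\begin{document}
\maketitle

\begin{abstract}
Let $q$ be a prime power. A semifield over $\fq$ is a finite division algebra over $\fq$ which need not be associative. In dimension four, the semifields with a nucleus larger than $\fq$ were classified by Cardinali, Polverino and Trombetti. The others have been classified only for $q\le 7$, by computer.

By studying the components of a quartic surface, we classify all four-dimensional semifields over $\fq$ for $q>32$, in every characteristic. Up to isotopy and Knuth's operations they form two explicit families. We also solve the isotopy problem. As a corollary, for every prime $p\ge 37$ there are exactly $(p^4+10p^2-8p+13)/8$ semifield planes of order $p^4$.
\end{abstract}

\section{Introduction}

Throughout, $q$ is a prime power. An $n$-dimensional \emph{presemifield} over $\fq$ is a bilinear map $\circ:A\times B\to C$ between $n$-dimensional $\fq$-spaces such that
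\[
X\circ Y=0\implies X=0\ \text{ or }\ Y=0 .
\]
It is a \emph{semifield} if $A=B=C$ and there is an identity element. Two presemifields are \emph{isotopic} if there are $\fq$-linear bijections $f,g,h$ with $f(X)\circ' g(Y)=h(X\circ Y)$. Every presemifield is isotopic to a semifield.

Presemifields are the same objects as $\fq$-linear MRD codes of $n\times n$ matrices with minimum distance $n$. When $q$ is prime, their isotopy classes correspond to the isomorphism classes of semifield planes of order $q^n$ \cite{Albert60}. We refer to \cite{Knuth,LP} for background.

The classification results closest to ours are the following.
\begin{itemize}
\item[(a)] For $n=2$ every semifield is a field \cite{Dickson}.
\item[(b)] For $n=3$ every semifield is isotopic to a field or to one of Albert's twisted fields \cite{Albert61}. This was proved by Menichetti in 1977 \cite{Men77}.
\item[(c)] The same conclusion was stated in \cite{Men96} for $n$ prime and $q$ large. Nagy and Zhou \cite{NZ} recently gave counterexamples in every prime dimension $n\ge5$.
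\item[(d)] For $n=4$, the semifields having $\F_{q^2}$ as a nucleus were classified by Cardinali, Polverino and Trombetti \cite{CPT}.
\item[(e)] For $n=4$ and no hypothesis on the nuclei, there are computer classifications for $q=2$ \cite{Kleinfeld}, $q=3$ \cite{Dempwolff}, $q=4,5$ \cite{CRR1} and $q=7$ \cite{CRR2}.
\end{itemize}

We settle the case $n=4$ for all $q>32$. We construct two families of presemifields, and we prove that every four-dimensional presemifield lies in the Knuth orbit of one of their members (Theorem \ref{main}). We then decide which members are isotopic. The number of isotopy classes is $(q^4+10q^2-8q+13)/8$ for $q$ odd and $(q^4+6q^2-12q+8)/8$ for $q$ even (Theorem \ref{count}). Only $O(q^2)$ of these classes are covered by (d). No computer calculation is used.

Our starting point is the method used by Bartoli, Ghiandoni, Giannoni and Marino \cite{BGGM} for scattered binomials. One treats the Frobenius conjugates of the unknowns as independent coordinates and obtains a variety whose degree does not depend on $q$. If this variety has no rational points and $q$ is large, Frobenius must move each of its components. We apply this to the determinant surface of a presemifield, and again to the curve along which its components meet. The determinant hypersurface was already used in \cite{Men77,Men96}. As \cite{NZ} shows, knowing how it factors is not enough, so most of our work goes into recovering the multiplication. For this we use the classical correspondence between determinantal representations and sheaves \cite{Beauville}.

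\section{Preliminaries}

We write $\bar x=x^q$ and $\N(x)=x\bar x$ for $x\in\F_{q^2}$, and $\N_4$ for the norm from $\F_{q^4}$ to $\fq$. From now on all presemifields are four-dimensional.

\subsection{Nuclei and Knuth orbits}

The \emph{nuclei} of a presemifield $\bS$ are the following sets of pairs of endomorphisms, where the identities are required for all $X,Y$:
\begin{gather*}
\cN_l=\{(f,h): f(X)\circ Y=h(X\circ Y)\},\qquad
\cN_m=\{(f,g): f(X)\circ Y=X\circ g(Y)\},\\
\cN_r=\{(g,h): X\circ g(Y)=h(X\circ Y)\}.
\end{gather*}
Each is a field $\fq$, $\F_{q^2}$ or $\F_{q^4}$, and the last case occurs only if $\bS$ is isotopic to $\F_{q^4}$. A nucleus is \emph{trivial} if it is $\fq$. The nuclei are defined by linear equations, so their dimensions can be computed over any extension field.

View $\circ$ as a trilinear form on $A\times B\times C^*$. Permuting the three factors gives an action of $S_3$ on isotopy classes which permutes the three nuclei \cite{Knuth,LP}. Its orbits are the \emph{Knuth orbits}. Exchanging $A$ and $B$ gives the \emph{opposite} presemifield.

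\subsection{Two families of presemifields}\label{families}

Both families come from the following observation.

\begin{lemma}\label{construction}
Let $A,B,D$ be $\fq$-spaces of dimension $4$ and let $V$ have dimension $8$. Let $\mu:A\times B\to V$ and $\nu:A\times V\to D$ be bilinear, let $\omega:\F_{q^2}^2\to V$ and $\Gamma:\F_{q^2}^2\to D$ be $\fq$-linear, and let $P$ be a $2\times2$ matrix of $\fq$-linear maps $A\to\F_{q^2}$. Suppose that
\begin{equation}\label{identities}
\nu(X,\mu(X,Y))=0,\qquad \nu(X,\omega(\xi))=\Gamma(P(X)\xi).
\end{equation}
Suppose also that $\mu$ has no zero divisors, that $\Gamma$ is bijective, and that $\det P(X)\neq0$ for $X\ne0$. Then the image $W$ of $\omega$ has dimension $4$, and $X\circ Y=\mu(X,Y)+W\in V/W$ is a presemifield.
\end{lemma}
\begin{proof}
If $X\neq0$ and $\nu(X,\omega(\xi))=0$, then $\xi=0$. So $\omega$ is injective, and $\mu(X,Y)\in W$ forces $\mu(X,Y)=0$.
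\end{proof}

\paragraph{The family $\bS_1(\rho,\sigma)$.} Let $\rho,\sigma\in\F_{q^4}$ satisfy
\begin{equation}\label{cond1}
\N_4(\rho)\ne1,\qquad \N_4(\sigma)\ne1,\qquad \N_4(\rho\sigma)\neq1,
\end{equation}
and put $\lambda=\rho\sigma^q$. Take $A=B=D=\F_{q^4}$ and $V=\F_{q^4}^2$, and identify $\F_{q^2}^2$ with $\F_{q^4}$. Define
\begin{equation}\label{munu1}
\begin{aligned}
\mu(x,y)&=\big(xy^q-\lambda x^qy,\ \ \lambda^{1+q^3}x^qy^{q^3}-x^{q^3}y^q\big),\\
\nu(x,(w,w'))&=x^{q^3}w+xw'+\lambda x^qw^{q^3},
\end{aligned}
\end{equation}
\begin{equation}\label{omega1}
P_\sigma(x)\xi=x^{q^3}\xi+\sigma x\xi^{q^2},\qquad
\omega(\xi)=(\xi,\ \rho\xi^q+\sigma\xi^{q^2}),\qquad \Gamma(\eta)=\eta+\rho\eta^q .
\end{equation}
Thus $x\circ y=w'-\rho w^q-\sigma w^{q^2}$, where $(w,w')=\mu(x,y)$.

\paragraph{The family $\bS_2(a,d,\lambda,s,t)$.} Let $a,d,\lambda,s,t\in\F_{q^2}$ satisfy
\begin{equation}\label{cond2}
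\N(a)\ne1,\qquad \N(\lambda)\ne1,\qquad \N(a\lambda)\ne1,\qquad d\notin\fq,\qquad (s,t)\ne(0,0),
\end{equation}
and put $\gamma=a\bar d$. Take $A=B=D=\F_{q^2}^2$ and $V=\F_{q^2}^4$. For $X=(x,y)$ and $Y=(u,v)$, define the components of $\mu(X,Y)$ and $\nu(X,w)$ by
\begin{equation}\label{munu2}
\begin{aligned}
\mu_1&=\lambda\bar xu-x\bar u, &\mu_2&=xv-\lambda yu,\\
\mu_3&=y\bar u-\bar xv, &\mu_4&=\lambda y\bar v-\bar yv+(1-\N(\lambda))\bar\gamma\bar x\bar u,\\
\nu_1&=yw_1+\bar xw_2+xw_3,\quad &\nu_2&=\bar yw_2+\lambda y\bar w_3+xw_4+\bar\gamma\bar x(w_1+\lambda\bar w_1).
\end{aligned}
\end{equation}
Let
\[
P_{a,d}(X)=\begin{pmatrix} y& ax+\bar x\\ \bar dx+\bar ad\bar x&\bar y\end{pmatrix},
\]
and define the components of $\omega(\xi)$ and $\Gamma(\eta)$ by
\begin{equation}\label{omega2}
\begin{aligned}
\omega_1&=s\xi_1+t\bar\xi_2, &\omega_2&=s\xi_2+dt\bar\xi_1,\\
\omega_3&=a(s\xi_2+\bar dt\bar\xi_1),\quad &\omega_4&=\bar ds\xi_1+dt\bar\xi_2+\lambda\N(a)(d\bar t\xi_2+\bar d\bar s\bar\xi_1),\\
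\Gamma_1&=s\eta_1+t\bar\eta_2, &\Gamma_2&=s\eta_2+dt\bar\eta_1+\lambda\bar a(d\bar t\eta_1+\bar s\bar\eta_2).
\end{aligned}
\end{equation}

\begin{prop}\label{exist}
For every $q$, these data satisfy the hypotheses of Lemma \ref{construction}. Hence they define presemifields $\bS_1(\rho,\sigma)$ and $\bS_2(a,d,\lambda,s,t)$.
\end{prop}
\begin{proof}
In both cases \eqref{identities} follows by expanding.

In the first family, the first component of $\mu$ has no zero divisors because $\N_4(\lambda)\neq1$. The map $\Gamma$ is bijective if and only if $\N_4(\rho)\ne1$. The form $\det P_\sigma=x^{q+q^3}-(\sigma x)^{1+q^2}$ has no non-zero root if and only if $\N_4(\sigma)\neq1$.

In the second family, suppose that $\mu(X,Y)=0$. Since $\N(\lambda)\ne1$, the equation $\mu_1=0$ gives $x\bar u=0$. If $x\ne0$, then $u=0$, and $\mu_2=0$ gives $v=0$. If $x=0\ne y$, then $\mu_3=\mu_4=0$ gives $u=v=0$. Next,
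\[
\det P_{a,d}=y\bar y-\gamma x^2-\bar\gamma\bar x^2-(\bar d+\N(a)d)\,x\bar x .
\]
This has no non-zero root if and only if $\bar d+\N(a)d\notin\fq$, that is, if and only if $\N(a)\ne1$ and $d\notin\fq$. Finally, for $(s,t)\neq(0,0)$ the kernel of $\Gamma_1$ consists of the vectors $(tz,-\bar s\bar z)$, and on them
\[
\Gamma_2=(d\,\N(t)-\N(s))(\bar z+\lambda\bar az).
\]
So, for $d\notin\fq$, the map $\Gamma$ is bijective if and only if $(s,t)\ne(0,0)$ and $\N(a\lambda)\neq1$.
\end{proof}

We also write $P_\sigma$ and $P_{a,d}$ for the presemifields $(X,\xi)\mapsto P(X)\xi$. They belong to the two families. Indeed, the product of $\bS_2(a,d,0,1,0)$ is
\begin{equation}\label{ranktwo}
(\mu_3-a\mu_2,\ \mu_4-\bar d\mu_1)=P_{a,d}(X)(\bar u,-v).
\end{equation}
The product of $\bS_1(0,\sigma)$ is $-x^{q^3}y^q-\sigma x^{q^2}y^{q^3}$. For $\sigma=0$ this is isotopic to $\F_{q^4}$. For $\sigma\neq0$, taking $q$-th powers shows that it is isotopic to $P_{\sigma'}$ with $\sigma'=\sigma^{-q^3}$.

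\subsection{Algebraic varieties}

Let $\K$ be the algebraic closure of $\fq$. Varieties and sheaves are taken over $\K$, and \emph{rational} means defined over $\fq$. If $A=\F_{q^4}$, the conjugates $x_j=x^{q^j}$, $j\in\mathbb Z/4\mathbb Z$, become independent coordinates on $A\otimes\K$. If $A=\F_{q^2}^2$, the same holds for $x,\bar x,y,\bar y$. A bar also denotes the conjugate of any object defined over $\F_{q^2}$.

Two matrices of linear forms are \emph{equivalent}, written $P\sim P'$, if $P'=UPU'$ with $U,U'$ constant and invertible. We use the following standard facts.

\begin{itemize}
\item[(F1)] An absolutely irreducible projective curve over $\fq$ of geometric genus $g$ has a rational point if $q+1>2g\sqrt q$. This is the Hasse--Weil bound \cite{HKT}, applied to the normalization.

\item[(F2)] On a normal surface, a torsion-free sheaf of depth two at all closed points is reflexive, and reflexive sheaves of rank one correspond to divisor classes \cite{Hart94}. On a plane they are the $\cO(j)$. On a smooth quadric they are the $\cO(i,j)$, with Hilbert polynomial $(m+i+1)(m+j+1)$. On a quadric cone they are the twists of $\cO$ and of the cokernel of a $2\times2$ matrix of linear forms. These have the Hilbert polynomials of $\cO(j,j)$ and $\cO(j+1,j)$, and we denote them by the same symbols.

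In particular, if an irreducible quadric has equation $\det P=0$ with $P$ of size $2$, then every such matrix is equivalent to $P$ or $P^T$. If the quadric is smooth, $\ker P(X)$ is constant along the lines of one ruling and varies along those of the other. On these lines $\coker P^T$ has degree $0$ and $1$, respectively. Transposition exchanges the two roles.

\item[(F3)] Let $O$ be a two-dimensional regular local ring with maximal ideal $(f,g)$. A torsion-free $O/(fg)$-module of rank one on both branches is isomorphic to $O/(fg)$ or to $O/(f)\oplus O/(g)$. A torsion-free sheaf of rank one on a nodal curve has the form $\pi_*\cL$, where $\pi$ is the normalization at a set of nodes and $\cL$ is invertible \cite{Seshadri}. We call these nodes \emph{separated}. An invertible sheaf on a chain of projective lines is determined by its degrees. On an oriented cycle of projective lines, those with all degrees zero are classified by a \emph{gluing constant} in $\K^*$.

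\item[(F4)] If a pencil of linear maps $B\to C$ has generic rank at most $2$, then all its members map some subspace $B'$ into some subspace $C'$ with $\operatorname{codim}B'+\dim C'=2$. This follows from Kronecker's normal form, which holds over any field \cite{Dieudonne}.

\item[(F5)] Matrices of linear forms over a finite field which are equivalent over $\K$ are equivalent over that field. This is a case of the Noether--Deuring theorem \cite{Lam}.
\end{itemize}

\subsection{Link with algebraic varieties}

Let $\bS$ be a presemifield and let $M(X):B\to C$ be the map $Y\mapsto X\circ Y$. Put $\Delta=\det M$. The quartic surface
\[
\cX:\ \Delta=0
\]
in $\PP(A)=\PP^3$ has no rational point. The \emph{corank of $M$ along a curve} is its corank at the generic point of the curve. Points where the corank is at least two are singular on $\cX$.

\begin{lemma}\label{lines}
One of $\cN_l,\cN_m$ is non-trivial if and only if $M$ has corank at least two along a line defined over $\F_{q^2}$.
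\end{lemma}
\begin{proof}
Extend scalars to $\F_{q^2}$. If $\cN_l$ or $\cN_m$ contains $\F_{q^2}$, take an eigenspace $L\subset A$ of this field. The maps $M(X)$, $X\in L$, have their images in a fixed plane of the vector space $C$ or vanish on a fixed plane of $B$. So they have rank at most two.

Conversely, let $L$ be a two-dimensional subspace on which $M$ has generic rank at most two. Since $\cX$ has no rational point, $A=L\oplus\bar L$. Take $B',C'$ as in (F4). If $\dim C'=1$, then $B'\cap\bar B'$ contains a rational $Y\ne0$, and $A\circ Y\subset C'+\bar C'$, which is impossible. If $\dim C'=2$, then $C=C'\oplus\bar C'$, and the projections onto $L$ and $C'$ show that $\cN_l$ is non-trivial. If $C'=0$, then $B=B'\oplus\bar B'$, and the projections onto $L$ and $\bar B'$ show that $\cN_m$ is non-trivial.
\end{proof}

Let $R$ be the coordinate ring of $A\otimes\K$. The components of $X\circ Y$ span a subspace $C^*\subset A^*\otimes B^*$. Define the graded module $F$ by
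\[
0\longrightarrow C^*\otimes R(-1)\xrightarrow{\ M^T\ }B^*\otimes R\longrightarrow F\longrightarrow0 .
\]
It is Cohen--Macaulay of dimension three, so it is the module of twisted global sections of its sheaf $\cF$. Its Hilbert polynomial is $2(m+1)(m+2)$. Its endomorphisms of degree zero form the algebra $\cN_r\otimes\K$.

\section{Structure of $\cX$}

\subsection{Reducibility of $\Delta$}

A quartic form over $\fq$ in at least three variables with no rational zero is irreducible over $\fq$, since a factor of degree one or two would have a zero. If it is reducible over $\K$, it is therefore a product of two distinct conjugate quadratic forms or of four distinct conjugate linear forms. In both cases it is square-free and proportional to $Q\bar Q$, with $Q$ defined over $\F_{q^2}$.

The next proof uses Hensel lifting, as in the effective Bertini theorems of \cite{Kaltofen}. It is the only source of the hypothesis $q>32$.

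\begin{prop}\label{reducible}
If $q>32$, then $\Delta$ is reducible over $\K$.
\end{prop}
\begin{proof}
We have $q\ge37$, so $q+1>6\sqrt q$. By (F1), no rational plane section of $\cX$ is absolutely irreducible. Each is thus a reduced union of two conjugate conics, possibly degenerate.

Fix one such section. It has at most six singular points. None is rational, so each lies on at most one rational line. If the conics are smooth, their rational tangents lie on a curve of degree at most two in the dual plane, so there are at most $2q+1$ of them. Hence some rational line meets $\cX$ in four distinct points.

Choose rational affine coordinates $T,U_1,U_2$ in which this line is $U_1=U_2=0$. Its point at infinity is not on $\cX$, so we may take $\Delta$ monic of degree four in $T$. By Hensel's lemma, $\Delta=\prod_{i=1}^4(T-\tau_i)$ with $\tau_i\in\K[[U_1,U_2]]$.

For each $c\in\fq$, the factorization of $\Delta(T,U_1,cU_1)$ into two quadratic polynomials splits the $\tau_i$ into two pairs. There are three splittings, so one of them occurs for at least five values of $c$. It gives
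\[
\Delta=(T^2+g_1T+g_2)(T^2+h_1T+h_2),\qquad g_i,h_i\in\K[[U_1,U_2]],
\]
where $g_i(U_1,cU_1)$ and $h_i(U_1,cU_1)$ are polynomials of degree at most $i$ for these $c$. A binary form of degree at most four with five zeros vanishes. So $g_i$ and $h_i$ have no terms of degree $j$ with $i<j\le4$. Truncating them at degree $i$, we get two quadratic polynomials whose product is congruent to $\Delta$ modulo $(U_1,U_2)^5$. This product has degree four, so it equals $\Delta$.
\end{proof}

For the rest of this section $q$ is arbitrary, and we assume that $\Delta$ is proportional to $Q\bar Q$.

\subsection{The curve $Q=\bar Q=0$}

Let $\cE$ be the complete intersection $Q=\bar Q=0$. Pencils of quadrics without rational base points were studied in \cite{BH} and used in \cite{CPT}. We prove the normal forms that we need.

\begin{prop}\label{curve}
In suitable coordinates, $\cE$ is one of the following curves.
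\begin{itemize}
\item[(I)] $A=\F_{q^4}$ and $\cE:\ x_0x_2=x_1x_3=0$.
\item[(II)] $A=\F_{q^2}^2$ and $\cE:\ x\bar x=y\bar y-\gamma x^2-\bar\gamma\bar x^2=0$, with $\gamma\in\F_{q^2}$.
\end{itemize}
\end{prop}
\begin{proof}
The curve $\cE$ is connected and has degree four. It contains no plane curve of degree at least three, since $Q$ and $\bar Q$ are coprime. So its components have genus at most one, and by (F1) Frobenius fixes none of them. Hence $\cE$ consists of lines or of two conjugate smooth conics.

Suppose it consists of lines. Two lines forming a Frobenius orbit are skew. By connectedness there are four distinct lines, and if they form two orbits they form a skew quadrilateral. If they form one orbit $L_0,\dots,L_3$, connectedness implies that $L_j$ meets $L_{j+1}$. If $L_0$ also met $L_2$, the four lines would be coplanar or would pass through a rational point. So again we have a skew quadrilateral. Taking its vertices as coordinate points gives (I), or (II) with $\gamma=0$.

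Two conics lie in distinct conjugate planes $x=0$ and $\bar x=0$. The member of the pencil $\langle Q,\bar Q\rangle$ through a further point of the first plane is $x\bar x$. Any other rational member is anisotropic on the subspace $x=\bar x=0$, so this subspace splits off orthogonally, in every characteristic. This gives (II).
\end{proof}

Thus $\cE$ is a reduced nodal curve. It is a cycle of four lines or, in type (II) with $\gamma\ne0$, of two conics. Frobenius acts on the cycle as a rotation. At the generic point of each component, the differentials of $Q$ and $\bar Q$ are independent.

\begin{prop}\label{normalP}
Suppose that $Q$ is absolutely irreducible and proportional to $\det P$, where $P$ is a $2\times2$ matrix of linear forms over $\F_{q^2}$.
\begin{itemize}
\item In type (I), one of $P,\bar P$ is equivalent to some $P_\sigma$ with $\N_4(\sigma)\neq0,1$, and the other is equivalent to no $P_\sigma$.
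\item In type (II), after exchanging $x$ and $\bar x$ if necessary, $P\sim P_{a,d}$ with $a\bar d=\gamma$, $\N(a)\neq1$ and $d\notin\fq$.
\end{itemize}
\end{prop}
\begin{proof}
In type (I), $Q$ is smooth. Conjugation takes each side of $\cE$ to an adjacent side. So exactly one of $P,\bar P$, say $P$, has constant kernel along $x_2=x_3=0$. Choose $\sigma$ with $\det P_\sigma$ proportional to $Q$. Over $\K$, the map $P_\sigma$ has matrix
$\left(\begin{smallmatrix}x_3&\sigma x_0\\ \sigma^{q^2}x_2&x_1\end{smallmatrix}\right)$,
whose kernel is also constant along that line. Now apply (F2) and (F5).

In type (II) we may write $Q=y\bar y-\ell\ell'$, where $\ell\ell'=\gamma x^2+cx\bar x+\bar\gamma\bar x^2$ for some $c$. The linear forms $\ell,\ell'$ can be taken over $\F_{q^2}$. This is clear if $Q$ is a cone. If $Q$ is smooth, it holds because $P$ distinguishes the two rulings, hence the two lines of $Q$ in the plane $y=0$. By (F2) and (F5), after ordering $\ell,\ell'$ we have
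$P\sim\left(\begin{smallmatrix}y&\ell\\ \ell'&\bar y\end{smallmatrix}\right)$.
If $\bar x$ does not occur in $\ell$, then $\gamma=0$ and we exchange $x$ and $\bar x$. Rescaling gives $\ell=ax+\bar x$, and then $\ell'=\bar dx+\bar\gamma\bar x$ with $a\bar d=\gamma$.

The remaining conditions on $\sigma,a,d$ say that $Q$ has no rational zero.
\end{proof}

\subsection{The module $F$}

Let $\cX_i$ be the irreducible components of $\cX$, and let $F_i\subset F$ be the submodule killed by the equation of $\cX_i$. The sum of the $F_i$ is direct, since $F$ has no embedded primes. Put
\[
G=F\Big/\bigoplus F_i ,
\]
and let $\cF_i$ and $\cG$ be the corresponding sheaves.

The sheaf $\cF_i$ is the kernel of a map from $\cF$ to a twist of $\cF$. So it has depth two at closed points, and $F_i$ is its module of twisted global sections. Since $\Delta$ is square-free, $\cF_i$ is reflexive of rank one on $\cX_i$. By the depth lemma, $\cG$ has no closed associated points. It is supported on the curves where two components of $\cX$ meet. By (F3), its length at the generic point of such a curve is $1$ if $M$ has corank one along the curve, and $0$ otherwise.

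\begin{lemma}\label{planes}
If $\cX$ consists of four planes, then $\cN_l$ or $\cN_m$ is non-trivial. If $\cN_r$ is also non-trivial, then $\bS$ is isotopic to $\F_{q^4}$.
\end{lemma}
\begin{proof}
The planes are $x_j=0$. The six edges of this tetrahedron form two Frobenius orbits, of sizes four and two. The sheaves $\cF_i$ are conjugate, so all have the form $\cO(j)$ with the same $j$. The coefficient of $m$ in the Hilbert polynomial of $\cG$ is then $-4j$. It counts the edges along which the corank is one, so there are $0$ or $4$ such edges. Hence the corank is at least two along the orbit of size two, and Lemma \ref{lines} applies.

If $\cN_r$ is non-trivial, then $M$ splits over $\F_{q^2}$ into two conjugate blocks. So the corank is at least two along the other four edges as well. Then $\cG=0$ and $F=\bigoplus F_i$, so $\cN_r$ has dimension four.
\end{proof}

\begin{theorem}\label{structure}
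Suppose that $\Delta$ is reducible over $\K$ and that $\bS$ has trivial nuclei. Then $Q$ is absolutely irreducible, and $M$ has corank one along every component of $\cE$. The module $G$ has a rational resolution
\begin{equation}\label{resolution}
0\longrightarrow D^*\otimes R(-2)\xrightarrow{\ \nu^T\ }V^*\otimes R(-1)\xrightarrow{\ \mu^T\ }B^*\otimes R\longrightarrow G\longrightarrow0
\end{equation}
with $\dim V=8$ and $\dim D=4$. Moreover, $\bS$ is obtained from $\mu$ and $\nu$ as in Lemma \ref{construction}, with $\det P$ proportional to $Q$.
\end{theorem}
\begin{proof}
By Lemma \ref{planes}, $Q$ is absolutely irreducible. Let $F_1$ and $F_2$ be killed by $Q$ and $\bar Q$, respectively. Suppose that the corank is at least two along some component of $\cE$. If $\cE$ has two orbits of components, this contradicts Lemma \ref{lines}. If it has one orbit, then $\cG=0$, so $F=F_1\oplus F_2$ and $\cN_r$ is non-trivial. Hence the corank is one along every component. As $Q$ and $\bar Q$ kill $G$, the sheaf $\cG$ is torsion-free of rank one on $\cE$.

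Write $\cF_1=\cO(i,j)$. Since $\cF_2$ is its conjugate,
\[
\chi(\cG(m))=2(1-i-j)m+4-2(i+1)(j+1).
\]
As $\deg\cE=4$, we get $i+j=-1$. Multiplication by $\bar Q$ induces a map
\begin{equation}\label{embedding}
\cG\longrightarrow \cF_1(2)/\bar Q\cF_1=\cF_1(2)|_{\cE}.
\end{equation}
It is injective, since $\bar Qf=\bar Qf_1$ with $f_1\in F_1$ implies $f-f_1\in F_2$. Its target has Hilbert polynomial $4m+6$, so $(i+1)(j+1)\ge-1$. The integers $i+1$ and $j+1$ have sum $1$, so their product is $0$. Therefore $\cF_1(1)$ is $\cO(1,0)$ or $\cO(0,1)$. Since $F_1$ is defined over $\F_{q^2}$, it has a resolution
\[
0\longrightarrow R(-2)^2\xrightarrow{\ P^T\ }R(-1)^2\longrightarrow F_1\longrightarrow0
\]
over that field, with $\det P$ proportional to $Q$.

The mapping cone of the inclusion $F_1\oplus F_2\to F$ gives \eqref{resolution}. In it, $V^*\subset A^*\otimes B^*$ is the preimage of the degree one part of $F_1\oplus F_2$, and it contains $C^*$. Let $W\subset V$ be the annihilator of $C^*$. Then $C=V/W$ and $X\circ Y=\mu(X,Y)+W$. By the construction of the cone, the induced map $D^*\otimes R(-2)\to W^*\otimes R(-1)$ is the presentation of $F_1\oplus F_2$. So over $\F_{q^2}$ the restriction of $\nu(X,\cdot)$ to $W$ is the sum of two conjugate blocks $P(X)$ and $\bar P(X)$. Taking rational vectors gives $\omega$ and $\Gamma$.
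\end{proof}

\section{Classification of four-dimensional semifields}

In Subsections \ref{sheafG} and \ref{subspaceW} we keep the hypotheses and notation of Theorem \ref{structure}. We determine first $\mu$ and $\nu$, and then $W$.

\subsection{The sheaf $\cG$}\label{sheafG}

We begin by defining model sheaves $\cG_\lambda$ on $\cE$, for $\lambda$ of norm different from $1$.

In type (I), let $\lambda\in\F_{q^4}^*$. Map the side of $\cE$ with coordinates $x_j,x_{j+1}$ to the line of $\PP(B)$ with coordinates $y_j,y_{j+1}$ by
\[
(y_j:y_{j+1})=(x_j:\lambda^{q^j}x_{j+1}).
\]
In type (II), let $\lambda\in\F_{q^2}$. Map the two halves of $\cE$ to $\PP(B)$ by
\[
(u:\bar u:v:\bar v)=
\begin{cases}(x:0:\lambda y:\bar y)&\text{on }\bar x=0,\\ (0:\bar x:y:\bar\lambda\bar y)&\text{on }x=0.\end{cases}
\]

For $\lambda\neq0$ these formulas define a morphism on $\cE$, and we let $\cG_\lambda$ be the pull-back of $\cO(1)$. The sheaf $\cG_\lambda(-1)$ has all degrees zero. For a suitable fixed orientation, its gluing constant is the norm of $\lambda$.

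For $\lambda=0$ in type (II), the formulas extend to a morphism on the disjoint union of the two halves. We let $\cG_0$ be the direct image on $\cE$ of the pull-back of $\cO(1)$. Its separated nodes are the two points with $x=\bar x=0$. If $\gamma\ne0$, it has degree $1$ on both conics. If $\gamma=0$, it has degree $1$ on the sides $\bar x=y=0$ and $x=\bar y=0$, and degree $0$ on the other two.

In every case the four coordinates of $B$ form a basis of $H^0(\cG_\lambda)$ and generate $\cG_\lambda$. The components of the map $\mu$ in \eqref{munu1} or \eqref{munu2}, together with their conjugates, are eight independent linear relations among these sections.

\begin{prop}\label{types}
In suitable rational coordinates, and after exchanging $P$ and $\bar P$ if necessary, one of the following holds.
\begin{itemize}
\item[(i)] $P=P_\sigma$ and $\cG\cong\cG_\lambda$ with $\sigma\lambda\ne0$, and $\mu,\nu$ are given by \eqref{munu1}.
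\item[(ii)] $P=P_{a,d}$ and $\cG\cong\cG_\lambda$, and $\mu,\nu$ are given by \eqref{munu2}.
\item[(iii)] $\cE$ has type (II) with $\gamma=0$, and $\cG$ is invertible with degrees $2,0,2,0$.
\end{itemize}
\end{prop}
\begin{proof}
Normalize $P$ by Proposition \ref{normalP}, and write $\cG=\pi_*\cL$ as in (F3). The set of separated nodes is Frobenius-stable. The degrees of $\cL$ are constant on Frobenius orbits, and they are non-negative because $\cG$ is globally generated. Their sum plus the number of separated nodes is $\chi(\cG)=4$.

Suppose that no node is separated. Then either (iii) holds or $\cG(-1)$ has all degrees zero. In the second case its gluing constant lies in $\fq^*$, because Frobenius preserves the orientation. It is not $1$, because \eqref{resolution} gives $H^0(\cG(-1))=0$. So $\cG\cong\cG_\lambda$ for some $\lambda\ne0$.

Suppose that some node is separated. If $\cE$ consists of two conics, then both nodes are separated and both degrees are $1$, so $\cG\cong\cG_0$.

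Now let $\cE$ be a quadrilateral. The target of \eqref{embedding} is invertible. It has degree $2$ on the two sides along which $\ker P$ varies, and degree $1$ on the other two. At a separated node $\cG$ is a sum of two modules, each supported on one branch, so \eqref{embedding} vanishes there. Hence on each side
\[
\deg\cL+\#\{\text{separated nodes on the side}\}\le\deg\cF_1(2).
\]
In particular, not all four nodes are separated. So $\cE$ has type (II) and exactly two opposite nodes are separated. Exchanging $x$ and $y$ turns $P_{0,d}$ into a matrix equivalent to $P_{0,1/d}$, so we may assume that these are the nodes with $x=\bar x=0$. The degrees are $1,0,1,0$. By the inequality, the degree is $1$ on the sides along which $\ker P_{0,d}$ varies, which are $\bar x=y=0$ and $x=\bar y=0$. So again $\cG\cong\cG_0$.

Finally, suppose that $\cG\cong\cG_\lambda$. By \eqref{resolution}, its global sections satisfy an eight-dimensional space of linear relations, so the relations found above span this space. By (F5), $\mu$ takes the stated form in rational coordinates. The stated $\nu$ gives four independent linear syzygies, and these span $D^*$.
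\end{proof}

We deal with case (iii) by passing to the opposite presemifield. Let $\cZ\subset\PP(A)\times\PP(B)$ be the scheme defined by $X\circ Y=0$. The \emph{bidegree} of a curve in $\cZ$ is the pair of its degrees with respect to the two factors.

\begin{lemma}\label{opposite}
The singular locus of $\cZ$ contains an irreducible curve of bidegree $(1,2)$ if and only if (iii) holds. It contains one of bidegree $(2,1)$ if and only if (ii) holds with $\lambda=0\ne a$.
\end{lemma}
\begin{proof}
The projection $\cZ\to\cX$ is an isomorphism over the points of corank one, and the other points are singular on $\cX$. So an irreducible curve of singular points of $\cZ$ is either contracted or mapped onto a component $\mathcal C$ of $\cE$. Since the corank along $\mathcal C$ is one, there is exactly one such curve over each $\mathcal C$, namely the closure of the graph of $X\mapsto\ker M(X)$. This map is given by the global sections of $\cG$. So the graph has bidegree $(\deg\mathcal C,\deg\cL|_{\mathcal C})$, and the claim follows from Proposition \ref{types}.
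\end{proof}

\subsection{The subspace $W$}\label{subspaceW}

\begin{prop}\label{W1}
In case (i), $\bS$ is isotopic to some $\bS_1(\rho,\sigma)$.
\end{prop}
\begin{proof}
Write $\Gamma(\eta)=\sum_{j=0}^3c_j\eta^{q^j}$ and $\omega(\xi)=(w,w')$. We compare the coefficients of the conjugates of $x$ in $\nu(x,\omega(\xi))=\Gamma(P_\sigma(x)\xi)$. The coefficient of $x^{q^2}$ gives $c_2\sigma^{q^2}\xi+c_3\xi^{q^3}=0$ for all $\xi$, so $c_2=c_3=0$. Those of $x^{q^3}$ and $x^q$ give
\[
w=c_0\xi,\qquad \lambda w^{q^3}=c_1\sigma^q\xi^{q^3}.
\]
As $\Gamma\ne0$, we have $c_0\ne0$. Multiplying $\xi$ and $\eta$ by $c_0$ replaces $\sigma$ by $\sigma c_0^{1-q^2}$ and reduces us to $c_0=1$. Put $\rho=c_1$. Then $\lambda=\rho\sigma^q$, and the coefficient of $x$ gives $w'=\rho\xi^q+\sigma\xi^{q^2}$. Finally, $\N_4(\rho)\neq1$ because $\Gamma$ is bijective.
\end{proof}

\begin{prop}\label{W2}
Let $\nu$ be given by \eqref{munu2}, and let $a\bar d=\gamma$. Any two $\fq$-linear maps $\omega,\Gamma$ with $\nu(X,\omega(\xi))=\Gamma(P_{a,d}(X)\xi)$ have the form \eqref{omega2}. In particular, in case (ii) $\bS$ is isotopic to some $\bS_2(a,d,\lambda,s,t)$.
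\end{prop}
\begin{proof}
Write $\Gamma_1=s\eta_1+t\bar\eta_2+c\eta_2+c'\bar\eta_1$. Since $\bar y$ does not occur in $\nu_1$, we have $c\xi_2+c'\bar\xi_1=0$ for all $\xi$, so $c=c'=0$. Now $\Gamma_1$ determines $\omega_1,\omega_2,\omega_3$. Taking $X=(0,1)$ gives $\Gamma_2(\xi)=\omega_2+\lambda\bar\omega_3$, and then the coefficient of $x$ in $\nu_2$ determines $\omega_4$. So there is at most one solution for each pair $(s,t)$, and \eqref{omega2} is one. In case (ii) the map $\Gamma$ is bijective, so \eqref{cond2} holds by the proof of Proposition \ref{exist}.
\end{proof}

\subsection{Main result}

Part (1) of the next theorem is the case treated in \cite{CPT}, written in our coordinates.

\begin{theorem}\label{main}
Let $q>32$ and let $\bS$ be a four-dimensional presemifield over $\fq$. Then the Knuth orbit of $\bS$ contains some $\bS_1(\rho,\sigma)$ or some $\bS_2(a,d,\lambda,s,t)$. More precisely:
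\begin{itemize}
\item[(1)] If $\cN_r$ is non-trivial, then $\bS$ is isotopic to $\F_{q^4}$, to some $P_\sigma$ with $\sigma\ne0$, or to some $P_{a,d}$. This holds for every $q$.
\item[(2)] If all nuclei are trivial, then $\bS$ is isotopic to some $\bS_1(\rho,\sigma)$, to some $\bS_2(a,d,\lambda,s,t)$, or to the opposite of some $\bS_2(a,d,0,s,t)$ with $a\ne0$.
\end{itemize}
\end{theorem}
\begin{proof}
If $\cN_r$ contains $\F_{q^2}$, the product has the form $P(X)\xi$, and $\Delta$ is proportional to $\det P\cdot\det\bar P$. So (1) follows from Lemma \ref{planes} and Proposition \ref{normalP}.

If all nuclei are trivial, then Theorem \ref{structure} applies to $\bS$ and to its opposite, by Proposition \ref{reducible}. In cases (i) and (ii) we use Propositions \ref{W1} and \ref{W2}. Passing to the opposite exchanges the two factors of $\PP(A)\times\PP(B)$. So in case (iii), Lemma \ref{opposite} shows that the opposite of $\bS$ is in case (ii) with $\lambda=0\neq a$. This proves (2).

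The first statement follows, since Knuth's operations permute the nuclei transitively and the presemifields in (1) belong to the two families.
\end{proof}

\section{Isotopy classes in the two families}

In this section $q$ is arbitrary unless stated otherwise.

\subsection{The surface $\cX$ for the two families}

\begin{prop}\label{nuclei}
The presemifield $\bS_1(\rho,\sigma)$ has trivial nuclei if and only if $\rho\sigma\ne0$. The presemifield $\bS_2(a,d,\lambda,s,t)$ has trivial nuclei if and only if $a\lambda\ne0$ or $st\ne0$. In these cases the maps $\mu,\nu$ of Subsection \ref{families} are those of Theorem \ref{structure}, and $\cG\cong\cG_\lambda$.
\end{prop}
\begin{proof}
If $\rho\sigma=0$, the product of $\bS_1$ is $-x^{q^3}y^q-\rho x^qy^{q^2}-\sigma x^{q^2}y^{q^3}$. It is $\F_{q^2}$-semilinear in $y$ or in $x$, so a nucleus is non-trivial.

Consider $\bS_2$ with $a\lambda=st=0$. The parameters $(a\bar d/d,\bar d,\lambda,t,s/\bar d)$ give the same $\mu$ and $W$, as one sees by evaluating their map $\omega$ at $(\bar\xi_2,d\bar\xi_1)$. So we may assume that $t=0$, and then that $s=1$. If $\lambda=0$, then $\cN_r$ is non-trivial by \eqref{ranktwo}. If $a=0$, the product is $(\mu_3,\mu_4-\bar d\mu_1)$. It satisfies $(cX)\circ Y=X\circ(\bar cY)$ for $c\in\F_{q^2}$, so $\cN_m$ is non-trivial.

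Now assume the stated conditions. Then $Q=\det P$ is absolutely irreducible. Through $\mu$, the space $W^*=V^*/C^*$ embeds in the degree one part of $F$. By \eqref{identities}, its elements $\xi_1,\xi_2$ satisfy $P\xi=0$ in $F$. So they are killed by $Q$, and their conjugates are killed by $\bar Q$. It follows that $\Delta$ is proportional to $Q\bar Q$ and that $W^*\subset F_1\oplus F_2$.

We claim that $M$ has corank one at a general point $X$ of each component of $\cE$. It suffices to treat one component in each Frobenius orbit. Over $\K$ we regard $\xi,\bar\xi$ as independent vectors, and likewise $\eta,\bar\eta$. Suppose that $\kappa\in D^*\otimes\K$ kills the image of $\nu(X,\cdot)$, and that
\[
\kappa\circ\Gamma=\kappa'\eta+\kappa''\bar\eta\qquad\text{with }\kappa'\ne0,\ \kappa''\ne0 .
\]
Then $\kappa'P(X)=\kappa''\bar P(X)=0$. Let $X\circ Y=0$, so that $\mu(X,Y)=\omega(\xi,\bar\xi)$ with $P(X)\xi=\bar P(X)\bar\xi=0$. Polarizing the first identity in \eqref{identities} gives, for every $X'$,
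\[
\kappa'P(X')\xi+\kappa''\bar P(X')\bar\xi=\kappa\,\nu(X',\mu(X,Y))=-\kappa\,\nu(X,\mu(X',Y))=0 .
\]
If $\xi\ne0$, the adjugate of $P(X)$ is a non-zero multiple of $\xi\kappa'$. So the first summand is a non-zero multiple of the differential of $Q$ at $X$. The same holds for $\bar\xi$ and $\bar Q$. The two differentials are independent, so $\xi=\bar\xi=0$. Thus $\ker M(X)=\ker\mu(X,\cdot)$. It remains to find $\kappa$ and to bound this kernel.

For $\bS_1$, let a subscript $j$ denote the $q^j$-th conjugate, and take $X$ on the side $x_2=x_3=0$. Use $\kappa=\lambda_3x_0\nu_2-x_1\nu_3$. In $\kappa\circ\Gamma$, the coordinates $\eta_2$ and $\eta_3$ belong to the two different blocks, and their coefficients $\lambda_3x_0$ and $\lambda_3\rho_2x_0-x_1$ are non-zero. The equation $\mu(X,Y)=0$ gives $y_2=y_3=0$ and $x_0y_1=\lambda x_1y_0$.

For $\bS_2$, take $X$ in the plane $\bar x=0$ and use $\kappa=\bar\lambda\bar y\nu_1+y\bar\nu_1-x\bar\nu_2$. In $\kappa\circ\Gamma$, the coefficients of $\eta_1$ and $\bar\eta_2$ are $\bar\lambda s\bar y-\bar d\bar tx$ and $\bar\lambda t\bar y-\bar sx$. They are non-zero if $st\ne0$. They are also non-zero if $a\lambda\ne0$, since the component is then a smooth conic. The equation $\mu(X,Y)=0$ gives $\bar u=0$, $xv=\lambda yu$ and $x\bar v=\bar yu$.

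This proves the claim. Every curve of singular points of $\cX$ lies in $\cE$, so $\cN_l$ and $\cN_m$ are trivial by Lemma \ref{lines}. A non-trivial $\cN_r$ would split $M$ into two blocks with determinants $Q$ and $\bar Q$, contrary to the claim.

By the proof of Theorem \ref{structure}, the degree one part of $F_1\oplus F_2$ has dimension four, so it is $W^*$. This identifies $\mu$ and $\nu$. Then $\cG$ surjects onto $\cG_\lambda$, and both are torsion-free of rank one, so they are isomorphic.
\end{proof}

\subsection{Isotopy invariants}

To a member of the two families with trivial nuclei we attach the subspaces
\[
\mathcal W=\{\nu(\cdot,w):w\in W\}\ \subset\ \mathcal V=\{\nu(\cdot,w):w\in V\}\ \subset\ \Hom(A,D).
\]
Two such presemifields are isotopic if and only if some $(f,h)\in\mathrm{GL}(A)\times\mathrm{GL}(D)$ takes one pair $(\mathcal V,\mathcal W)$ to the other. Indeed, the resolution \eqref{resolution} and the subspace $W$ are determined by $F$. Conversely, $V\cong\mathcal V$, and the dual of \eqref{resolution} is exact at $B$ and $V$ because $G$ has codimension two. So $\mu$ identifies $B$ with the space of linear maps $\varphi:A\to V$ for which $\nu(X,\varphi(X))$ vanishes identically.

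\begin{lemma}\label{substitutions}
Let each of $P,P'$ be some $P_\sigma$ with $\sigma\ne0$ or some $P_{a,d}$. Suppose that $P'\circ f$ is equivalent to $P$ or $\bar P$, where $f\in\mathrm{GL}(A)$. Then one of the following holds.
\begin{itemize}
\item Both are of the form $P_\sigma$, and $f(x)=cx^{q^j}$.
\item Both have $a\ne0$, and up to scaling $x$ and $y$, the map $f$ sends $(x,y)$ to $(x,y)$, $(\bar x,\bar y)$, $(\bar x,y)$ or $(x,\bar y)$.
\item Both have $a=0$, and up to scaling $x$ and $y$, the map $f$ sends $(x,y)$ to $(x,y)$, $(\bar x,\bar y)$, $(y,x)$ or $(\bar y,\bar x)$.
\end{itemize}
\end{lemma}
\begin{proof}
The map $f$ takes $\cE$ to $\cE'$ and commutes with Frobenius. If these curves are quadrilaterals, it permutes the coordinate points. When $a=0$, it also preserves the pair of sides along which the kernels of $P$ and $\bar P$ vary. When $a\ne0$, it preserves the only reducible member $x\bar x$ of the pencil. Hence it preserves the line $x=\bar x=0$, the two nodes on this line, and its polar line $y=\bar y=0$ with respect to the other members.
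\end{proof}

\begin{theorem}\label{iso1}
Let $\rho\sigma\rho'\sigma'\ne0$. Then $\bS_1(\rho,\sigma)$ and $\bS_1(\rho',\sigma')$ are isotopic if and only if $\N_4(\rho)=\N_4(\rho')$ and $\N_4(\sigma)=\N_4(\sigma')$.
\end{theorem}
\begin{proof}
Replace $x$ by $cx$ and multiply $\nu$ by $c'$. This gives the pair $(\mathcal V,\mathcal W)$ with parameters
\[
\big(\rho\, c'^{\,1-q},\ \ \sigma c^{1-q}c'^{\,1-q^2}\big).
\]
By Hilbert's Theorem 90, the condition is sufficient.

Conversely, let $(f,h)$ take one pair to the other. Restricting to $\mathcal W$, we see that Lemma \ref{substitutions} applies. Raising all variables to the $q$-th power gives the parameters $(\rho^q,\sigma^q)$. So we may assume that $f$ is the identity. Then $P_\sigma\sim P_{\sigma'}$ by Proposition \ref{normalP}, and the determinants give $\N_4(\sigma)=\N_4(\sigma')$. The gluing constants give $\N_4(\lambda)=\N_4(\lambda')$.
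\end{proof}

For the second family, put $\zeta=d\,\N(t)/\N(s)$ if $st\ne0$, and $\zeta=d/\bar d$ if $st=0$. We use the convention $0^{-1}=0$.

\begin{theorem}\label{iso2}
Two presemifields $\bS_2(a,d,\lambda,s,t)$ and $\bS_2(a',d',\lambda',s',t')$ with trivial nuclei are isotopic if and only if the following three conditions hold:
\begin{itemize}
\item $(\N(a'),\N(\lambda'))$ equals $(\N(a),\N(\lambda))$ or $(\N(a)^{-1},\N(\lambda)^{-1})$;
\item $st$ and $s't'$ are both zero or both non-zero;
\item $\zeta'\in\{\zeta,\bar\zeta,\zeta^{-1},\bar\zeta^{-1}\}$.
\end{itemize}
\end{theorem}
\begin{proof}
Consider the following moves, where $c,c_1,c_2,c_3\in\F_{q^2}^*$.
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|c|c|c|c}
 &\text{condition}&f(x,y)&(\nu_1',\nu_2')&(\eta_1',\eta_2')\\ \hline
0&&(x,y)&(\nu_1,\nu_2)&(\eta_1/c,\ \eta_2/c)\\
1&&(c_1x,c_2y)&\big(\frac{c_3}{c_2}\nu_1,\ \frac{c_3\bar c_1}{\N(c_2)}\nu_2\big)&\big(\eta_1,\ \frac{\bar c_1}{\bar c_2}\eta_2\big)\\
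2&&(\bar x,\bar y)&(\bar\nu_1,\bar\nu_2)&(\bar\eta_1,\bar\eta_2)\\
3&&(x,y)&(\nu_1,\nu_2)&(\bar\eta_2,\ d\bar\eta_1)\\
4&a\lambda\ne0&(\bar x,y)&(\nu_1,\ \bar\nu_2/\bar\lambda)&(\eta_1,\ a\eta_2)\\
5&\lambda=0\ne a&(x,\bar y)&(\nu_2,\ \bar\gamma\nu_1)&(\eta_2,\ \bar\gamma\eta_1)\\
6&a=0\ne\lambda&(y,x)&(\nu_2,\nu_1)&(\eta_2,\eta_1)
\end{array}
\]
In each row, substitute $f(X)$ for $X$ in $\nu$ and in $\eta=P_{a,d}(X)\xi$. Then $(\nu_1',\nu_2')$ again has the form \eqref{munu2} after a change of the variables $w_i$. Likewise $\eta'=P_{a',d'}(X)\xi'$ after a change of $\xi$. By Proposition \ref{W2}, we can read $s'$ and $t'$ from the identity $\nu_1'=s'\eta_1'+t'\bar\eta_2'$ on $W$. The new parameters are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
 &a'&d'&\lambda'&s'&t'\\ \hline
0&a&d&\lambda&cs&\bar ct\\
1&ac_1/\bar c_1&d\,\N(c_1/c_2)&\lambda c_3/\bar c_3&sc_3/c_2&tc_3/c_1\\
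2&\bar a&\bar d&\bar\lambda&\bar s&\bar t\\
3&a\bar d/d&\bar d&\lambda&t&s/\bar d\\
4&1/a&\N(a)\bar d&1/\bar\lambda&s&t/\bar a\\
5&\bar d/\bar\gamma&\N(a)\bar d&0&s&dt/\gamma\\
6&0&1/d&1/\bar\lambda&s&dt
\end{array}
\]
Moves 0 to 3 fix $\N(a)$ and $\N(\lambda)$, and moves 4 to 6 invert both. Moves 0 and 1 fix $\zeta$, move 3 inverts it, and the others conjugate it. So every move respects the three conditions.

Suppose that the conditions hold. Using moves 2 to 6, we may assume that the two norms and $\zeta$ agree, and that $t=t'=0$ if $st=0$. By Hilbert's Theorem 90, choose $c_1$ and $c_3$ to match $a$ and $\lambda$. If $st\neq0$, choose $c$ to match $t$ and $c_2$ to match $s$; then $d$ matches because $\zeta$ does. If $t=0$, choose $c_2$ to match $d$ and $c$ to match $s$. So the presemifields are isotopic.

Conversely, let $(f,h)$ take one pair $(\mathcal V,\mathcal W)$ to the other. The curve $\cE$ determines whether $a=0$, and the sheaf $\cG$ determines whether $\lambda=0$. If $a=\lambda=0$, then $f$ preserves the separated nodes, so it does not exchange $x$ and $y$. By Lemma \ref{substitutions}, after composing with moves we may assume that $f$ is the identity.

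Then $\gamma=\gamma'$ and $\cG_\lambda\cong\cG_{\lambda'}$, so $\N(\lambda)=\N(\lambda')$. Move 1 with $c_1=c_2=1$ reduces us to $\lambda=\lambda'$. Now $h$ comes from a rational automorphism of $\cG_\lambda$. These form the group $\fq^*$ if $\lambda\ne0$ and $\F_{q^2}^*$ if $\lambda=0$, so all are given by the same move. Thus we may assume that $\mathcal W=\mathcal W'$.

Move 3 exchanges $P$ and $\bar P$. After applying it if necessary, we have $P_{a,d}=UP_{a',d'}U'$ and $\Gamma'=\Gamma\circ U$. Comparing the coefficients of $y$, $\bar y$ and $\bar x$ shows that $U$ is scalar and $U'=U^{-1}$. So the parameters differ by move 0.
\end{proof}

The same substitutions handle the presemifields of Theorem \ref{main}(1).

\begin{prop}\label{iso3}
Let $\sigma\ne0$. The isotopy class of $P_\sigma$ determines and is determined by $\N_4(\sigma)$. That of $P_{a,d}$ determines and is determined by $\N(a)$ and $d/\bar d$, each taken up to inversion. No $P_\sigma$ is isotopic to a $P_{a,d}$. All three nuclei of $P_{0,d}$ are non-trivial, and in the other cases only $\cN_r$ is.
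\end{prop}
\begin{proof}
Since $\det P$ is absolutely irreducible, these presemifields are not isotopic to a field, and $\cN_r=\F_{q^2}$. So an isotopy is $\F_{q^2}$-semilinear on $B$ and $C$, and Lemma \ref{substitutions} applies. The invariants are obtained as in the last two proofs, keeping track of $P$ alone. Here moves 4 and 5 are available whenever $a\ne0$, and move 6 whenever $a=0$.

If $a=0$, then $(x,y)\mapsto(cx,cy)$ and $(x,y)\mapsto(\bar cx,cy)$ give elements of $\cN_l$ and $\cN_m$ for every $c\in\F_{q^2}$. In the other cases $\cE$ contains no line defined over $\F_{q^2}$, and we apply Lemma \ref{lines}.
\end{proof}

\subsection{The number of four-dimensional semifields}

\begin{theorem}\label{count}
For $q>32$, the number of isotopy classes of four-dimensional semifields over $\fq$ is
\[
\frac{q^4+10q^2-8q+13}{8}\quad\text{if $q$ is odd},\qquad\qquad
\frac{q^4+6q^2-12q+8}{8}\quad\text{if $q$ is even}.
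\]
For every $q$ there are at least this many classes.
\end{theorem}
\begin{proof}
Put $e=\lceil q/2\rceil$ and $r=\lfloor q^2/4\rfloor$. Inversion has $e-1$ orbits on $\fq\setminus\{0,1\}$. It has $e$ orbits on the set of values $d/\bar d$ with $d\notin\fq$. The group generated by conjugation and inversion has $r$ orbits on $\F_{q^2}\setminus\fq$. There are $(q-2)(q-3)$ pairs of elements of $\fq\setminus\{0,1\}$ whose product is not $1$, and simultaneous inversion fixes none of them.

By Proposition \ref{nuclei} and Lemma \ref{opposite}, the three alternatives in Theorem \ref{main}(2) are mutually exclusive. Theorems \ref{iso1} and \ref{iso2} and Proposition \ref{iso3} now give the following numbers of classes.
\begin{center}
\begin{tabular}{ll|l}
nuclei & presemifields & classes\\ \hline
all non-trivial & $\F_{q^4}$ and $P_{0,d}$ & $1+e$\\
one non-trivial & Knuth orbits of $P_\sigma$, $P_{a,d}$ with $\sigma,a\ne0$ & $3\big(q-2+e(e-1)\big)$\\
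trivial & $\bS_1$ & $(q-2)(q-3)$\\
trivial & $\bS_2$ with $a\lambda\ne0$ & $(q-2)(q-3)(r+e)/2$\\
trivial & $\bS_2$ with exactly one of $a,\lambda$ zero & $2(e-1)r$\\
trivial & $\bS_2$ with $a=\lambda=0$ & $r$\\
trivial & opposites of $\bS_2$ with $\lambda=0\ne a$ & $(e-1)r$
\end{tabular}
\end{center}
Their sum is the stated number. For $q>32$ the list is complete by Theorem \ref{main}.
\end{proof}

Over a prime field every additive map is linear. So \cite{Albert60} gives the following.

\begin{cor}
For every prime $p\ge37$ there are exactly $(p^4+10p^2-8p+13)/8$ semifield planes of order $p^4$ up to isomorphism, including the Desarguesian plane.
\end{cor}

\begin{remark}
For $q=2$ and $q=7$ the formulas give $3$ and $356$, in agreement with the computer enumerations of \cite{Kleinfeld} and \cite{CRR2}. For $q=3$ they give $20$, whereas there are $27$ semifield planes of order $81$ \cite{Dempwolff}. So some restriction on $q$ is necessary in Theorem \ref{main}. We do not know whether the theorem holds for $8\le q\le32$.
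\end{remark}

\begin{thebibliography}{99}

\bibitem{Albert60}
{\sc Albert, A.~A.} Finite division algebras and finite planes. {\em Proc. Sympos. Appl. Math. 10\/} (1960), 53--70.

\bibitem{Albert61}
{\sc Albert, A.~A.} Generalized twisted fields. {\em Pacific J. Math. 11\/} (1961), 1--8.

\bibitem{BGGM}
{\sc Bartoli, D., Ghiandoni, F., Giannoni, A., and Marino, G.} Towards the classification of scattered binomials. arXiv preprint, February 2025.

\bibitem{Beauville}
{\sc Beauville, A.} Determinantal hypersurfaces. {\em Michigan Math. J. 48\/} (2000), 39--64.

\bibitem{BH}
{\sc Bruen, A.~A., and Hirschfeld, J.~W.~P.} Intersections in projective space II: pencils of quadrics. {\em European J. Combin. 9\/} (1988), 255--270.

\bibitem{CPT}
{\sc Cardinali, I., Polverino, O., and Trombetti, R.} Semifield planes of order $q^4$ with kernel $\F_{q^2}$ and center $\fq$. {\em European J. Combin. 27\/} (2006), 940--961.

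\bibitem{CRR1}
{\sc Combarro, E.~F., R\'ua, I.~F., and Ranilla, J.} New advances in the computational exploration of semifields. {\em Int. J. Comput. Math. 88\/} (2011), 1990--2000.

\bibitem{CRR2}
{\sc Combarro, E.~F., R\'ua, I.~F., and Ranilla, J.} Finite semifields with $7^4$ elements. {\em Int. J. Comput. Math. 89\/} (2012), 1865--1878.

\bibitem{Dempwolff}
{\sc Dempwolff, U.} Semifield planes of order 81. {\em J. Geom. 89\/} (2008), 1--16.

\bibitem{Dickson}
{\sc Dickson, L.~E.} Linear algebras in which division is always uniquely possible. {\em Trans. Amer. Math. Soc. 7\/} (1906), 370--390.

\bibitem{Dieudonne}
{\sc Dieudonn\'e, J.} Sur la r\'eduction canonique des couples de matrices. {\em Bull. Soc. Math. France 74\/} (1946), 130--146.

\bibitem{Hart94}
{\sc Hartshorne, R.} Generalized divisors on Gorenstein schemes. {\em K-Theory 8\/} (1994), 287--339.

\bibitem{HKT}
{\sc Hirschfeld, J.~W.~P., Korchm\'aros, G., and Torres, F.} {\em Algebraic Curves over a Finite Field}. Princeton University Press, 2008.

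\bibitem{Kaltofen}
{\sc Kaltofen, E.} Effective Noether irreducibility forms and applications. {\em J. Comput. System Sci. 50\/} (1995), 274--295.

\bibitem{Kleinfeld}
{\sc Kleinfeld, E.} Techniques for enumerating Veblen--Wedderburn systems. {\em J. Assoc. Comput. Mach. 7\/} (1960), 330--337.

\bibitem{Knuth}
{\sc Knuth, D.~E.} Finite semifields and projective planes. {\em J. Algebra 2\/} (1965), 182--217.

\bibitem{Lam}
{\sc Lam, T.~Y.} {\em A First Course in Noncommutative Rings}, 2nd ed. Springer, 2001.

\bibitem{LP}
{\sc Lavrauw, M., and Polverino, O.} Finite semifields. In {\em Current Research Topics in Galois Geometry}. Nova Science, 2011.

\bibitem{Men77}
{\sc Menichetti, G.} On a Kaplansky conjecture concerning three-dimensional division algebras over a finite field. {\em J. Algebra 47\/} (1977), 400--410.

\bibitem{Men96}
{\sc Menichetti, G.} $n$-dimensional algebras over a field with a cyclic extension of degree $n$. {\em Geom. Dedicata 63\/} (1996), 69--94.

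\bibitem{NZ}
{\sc Nagy, G.~P., and Zhou, Y.} Semifields in prime dimensions and counterexamples to Kaplansky's conjecture. arXiv:2609.32651, 2026.

\bibitem{Seshadri}
{\sc Seshadri, C.~S.} Fibr\'es vectoriels sur les courbes alg\'ebriques. {\em Ast\'erisque 96\/} (1982).

\end{thebibliography}

\end{document}
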